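\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\mypar}{\par\medskip\noindent\refstepcounter{subsubsection}\textbf{(\thesubsubsection)}\space}
\newenvironment{thm}{\mypar\textbf{Theorem.}\itshape}{\par\medskip}
\newenvironment{prop}{\mypar\textbf{Proposition.}\itshape}{\par\medskip}
\newenvironment{lm}{\mypar\textbf{Lemma.}\itshape}{\par\medskip}
\newtheorem*{thm-no-num}{Theorem}
\newcommand{\parref}[1]{(\ref{#1})}

\newcommand{\Acal}{\mathcal A}\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}\newcommand{\Fcal}{\mathcal F}
\newcommand{\Kcal}{\mathcal K}\newcommand{\Lcal}{\mathcal L}
\newcommand{\Mcal}{\mathcal M}\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ocal}{\mathcal O}\newcommand{\Scal}{\mathcal S}
\newcommand{\Ucal}{\mathcal U}\newcommand{\Zcal}{\mathcal Z}
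\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\II}{\mathrm{II}_{1,1}}\newcommand{\NL}{\mathrm{NL}_l}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Mt}{\widetilde{\Mcal}}\newcommand{\Kt}{\widetilde{\Kcal}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\SO}{SO}

\begin{document}
\title[Picard group of K3 moduli in every degree and characteristic]{Integral Picard group of the stacks of polarized K3 surfaces in every degree and every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integral Picard group of the stack $\Mcal_{2l}$ of polarized K3 surfaces with at most rational double points, for every degree $2l\geq 4$, over every field and over $\ZZ$. The group is free and does not depend on the base. It is generated by the Hodge line bundle and at most $l$ explicit Noether--Lefschetz divisors, and the relations are given by the integral Jacobi cusp forms of weight $4$ and index $l$.

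The main tool is the logarithmic derivative of the Fourier--Jacobi expansion of a modular form in characteristic $p$.

We conclude by extracting an explicit basis for $2l\leq 32$.
\end{abstract}
\maketitle

\section*{Introduction}
The Picard groups of the moduli stacks of curves are known with integer coefficients and with explicit generators, by work of Mumford \cite{Mum65} and of Arbarello and Cornalba \cite{AC87}. They have also been computed over bases other than $\CC$, see \cite{FO10} and \cite{FV}.

For the stack $\Mcal_{2l}$ of primitively polarized K3 surfaces of degree $2l$ with at most rational double points, most results concern rational coefficients and characteristic zero. Bruinier \cite{Bru02b} found the dimension of the span of the Noether--Lefschetz divisors. Maulik and Pandharipande \cite{MaP13} conjectured that this span is the whole rational Picard group; this was proved in \cite{GLT15} in low degree and in \cite{BLMM17} in general. Rational generators and relations are computed in \cite{Pet} and \cite{BBFW}.

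With integer coefficients, Di Lorenzo \cite{DL} showed that for $l=2,3,4$, in characteristic zero, the Hodge class $\lambda_1$ and two or three elliptic Noether--Lefschetz divisors form a basis of $\Pic(\Mcal_{2l})$. Di Lorenzo, Fringuelli and Vistoli \cite{DFV} then proved that $\Pic(\Mcal_{2l,\CC})$ is free of finite rank for every $l$, leaving open the problem of finding generators.

Here we give generators and relations for all $l\geq 2$ and in all characteristics, including $2$ and those dividing $l$. Let $\Dcal_{d,h}$ be the Noether--Lefschetz divisor of surfaces carrying a class of degree $d$ and square $2h-2$ (see \parref{par:stacks}). Set
\[ I_l:=\{1\leq d\leq l \ :\ 4l\nmid d^2\},\qquad h(d):=\lfloor d^2/4l\rfloor+1,\qquad \Dcal_d:=\Dcal_{d,h(d)}. \]
Put $\varepsilon_d:=2$ if $d=l\equiv 1 \pmod 4$, and $\varepsilon_d:=1$ otherwise. Let $J^{\rm cusp}_{4,l}(\ZZ)$ be the group of Jacobi cusp forms of weight $4$ and index $l$ with integral Fourier coefficients.

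\begin{thm-no-num}
Let $l\geq 2$, and let $k$ be any field or $\ZZ$. Then $\Pic(\Mcal_{2l,k})$ is free, and there is an exact sequence
\[ 0\to J^{\rm cusp}_{4,l}(\ZZ)\to \ZZ\cdot\lambda_1\oplus\bigoplus_{d\in I_l}\ZZ\cdot[\Dcal_d]\to\Pic(\Mcal_{2l,k})\to 0, \]
where the first map is
\[ \sum c(n,r)q^n\zeta^r\longmapsto -\frac{c(1,0)}{2}\,\lambda_1+\sum_{d\in I_l}\frac{c(h(d),d)}{\varepsilon_d}\,[\Dcal_d]. \]
The group is already generated by $\lambda_1$ and the $[\Dcal_d]$ for which the fractional part of $d^2/4l$ is at most $11/12$.
\end{thm-no-num}

For $l=2,3,4$ there are no such cusp forms, and we recover the bases of \cite{DL}, now over every field. More generally:

\begin{thm-no-num}
For $2\leq l\leq 16$, a basis of $\Pic(\Mcal_{2l,k})$ is formed by $\lambda_1$ and the $[\Dcal_d]$ with $d\in I_l$, omitting the following values of $d$:
\[\begin{array}{c|c|c|c|c|c}
l & 2,3,4,5,6,8,9,12 & 7 & 10,11 & 13 & 14,15,16\\ \hline
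\text{omitted } d & \text{none} & 5 & 6 & 7,10 & 7
\end{array}\]
\end{thm-no-num}

For larger $l$ the first theorem yields a basis by linear algebra over $\ZZ$. We do not know whether a basis can always be chosen among $\lambda_1$ and the Noether--Lefschetz divisors themselves.

The proof starts from the theorem of \cite{BLMM17} and from the integral models of orthogonal Shimura varieties. Suppose that a combination of Noether--Lefschetz divisors is divisible by $p$ in characteristic $p$. The logarithmic derivative of a rational section expressing this fact produces a Jacobi form modulo $p$. This form lifts to $\ZZ$, and its Borcherds product accounts for the divisibility. The step is modelled on the formula of Gritsenko and Nikulin \cite{GN98}, which recovers the input of a Borcherds product from its first two Fourier--Jacobi coefficients. Two further points are needed: a comparison of \'etale cohomology that remains valid when $p^2$ divides $l$, and the fact that the period map misses no divisor in characteristic $p$.

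\subsection*{Structure of the paper}
Section \ref{sec:jacobi} contains the facts on Jacobi forms that we need, and introduces an abstract group $\NL$ of Noether--Lefschetz classes.

Section \ref{sec:recap} reviews the moduli of K3 surfaces and the associated Shimura varieties in mixed characteristic.

Section \ref{sec:Pic} identifies $\NL$ with the Picard group of the Shimura variety in every characteristic (Theorem \ref{thm:PicU}) and deduces the first theorem.

Section \ref{sec:computations} proves the second theorem and computes the class of the divisor of singular surfaces.

\section{Jacobi forms with integral coefficients}\label{sec:jacobi}
We first prove a vanishing lemma and a lifting lemma for Jacobi forms in positive characteristic. We then define $\NL$ and prove a bound of Sturm type for it (Proposition \ref{prop:sturm}).

\subsection{Vanishing and lifting}
\mypar Let $\Ecal\to\Mcal_{1,1}$ be the universal elliptic curve over $\ZZ$, with Hodge bundle $\omega$. Let $P\neq0$ be a positive definite even lattice, with $Q(r)=(r,r)/2$. It determines a symmetric line bundle $\Theta_P$ on the abelian scheme $\Ecal\otimes P$, rigidified along the zero section. A \emph{Jacobi form} of weight $a$ and index $P$ over a ring $R$ is a section of $\omega^a\otimes\Theta_P$ on $(\Ecal\otimes P)_R$. Over $\CC$ these are the weakly holomorphic Jacobi forms.

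The Tate curve gives a Fourier expansion $\sum c(n,r)q^n\zeta^r$, with $n\in\ZZ$ and $r\in P^\vee$, for which the $q$-expansion principle holds (see \cite{EZ85}, \cite{Kra95}). The coefficient $c(n,r)$ depends only on $Q(r)-n$ and on $r$ modulo $P$. It is called \emph{polar} if $Q(r)>n$.

For $P=\langle 2l\rangle$ we write $J_{a,l}(R)$ for the module of Jacobi forms. We identify $P^\vee$ with $\ZZ$ and put $c[m,\gamma]:=c(n,r)$, where $m=r^2/4l-n$ and $\gamma=r \bmod 2l$. For example, a vector $u\in E_8$ with $Q(u)=l$ gives
\[ \theta_u:=\sum_{\alpha\in E_8}q^{Q(\alpha)}\zeta^{(\alpha,u)}\in J_{4,l}(\ZZ). \]

\begin{lm}\label{lm:vanishing}
A Jacobi form of weight $0$ over a field whose polar coefficients all vanish is zero.
\end{lm}
\begin{proof}
We may assume that the field is algebraically closed. Take $\alpha,\beta\in P\otimes\QQ$ with denominators invertible in the field and $\alpha\notin P^\vee$. They define a torsion section $\alpha\tau+\beta$ over a modular curve $Y(N)$, along which $\Theta_P$ has finite order. As in \cite[Thm.~1.3]{EZ85}, a power of
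\[ \sum c(n,r)\,e^{2\pi i(r,\beta)}\,q^{\,n+(r,\alpha)+Q(\alpha)} \]
is therefore the expansion of a regular function on $Y(N)$. The expansions at the other cusps have the same shape, with other pairs $(\alpha,\beta)$. Each exponent is at least $Q(r+\alpha)\geq0$, so the function is constant. It is zero because $r+\alpha\neq 0$. Letting $\beta$ vary, we get $c(n,r)=0$ for all $n,r$.
\end{proof}

Put $\Lambda_0:=E_8^{2}\oplus\langle 2l\rangle$, and let $\vartheta=\sum_{r\in E_8^2}q^{Q(r)}\zeta^r$, a Jacobi form of weight $8$ and index $E_8^2$.

\begin{lm}\label{lm:lifting}
Every Jacobi form of weight $0$ and index $\Lambda_0$ over a field $k$ equals $\vartheta\varphi$ for some $\varphi\in J_{-8,l}(\ZZ)\otimes k$.
\end{lm}
\begin{proof}
Since $E_8^2$ is unimodular, the pushforward of $\omega^8\otimes\Theta_{E_8^2}$ to $\Mcal_{1,1}$ is a line bundle. Its section $\vartheta$ has no zero over $\CC$ and is divisible by no prime, so it is a trivialization. It remains to show that $J_{-8,l}(k)=J_{-8,l}(\ZZ)\otimes k$.

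We have $\Theta_{\langle2l\rangle}=\Ocal(2l\cdot 0)\otimes\omega^{2l}$, and forms of even weight are invariant under $-1$. Hence $J_{-8,l}$ is the module of sections of the vector bundle $\Fcal_l$ on $\Mcal_{1,1}$ of polynomials of degree $\leq l$ and weight $2l-8$ in the Weierstrass coordinate $x$. It suffices to prove that $H^1(\Mcal_{1,1},\Fcal_l)=0$.

For $l\leq 2$, the bundle $\Fcal_l$ is filtered with quotients among $\omega^{-8},\omega^{-6},\omega^{-4}$. The group $H^1(\omega^a)$ is killed by a power of $6$, and its $p$-torsion is the cokernel of reduction modulo $p$ on $H^0(\omega^a)$. By \cite{Del75}, the rings of modular forms modulo $2$ and $3$ are $\FF_2[a_1,\Delta^{\pm1}]$ and $\FF_3[b_2,\Delta^{\pm1}]$. In weights $-8,-6,-4$ they are spanned by monomials in $c_4,c_6,\Delta^{\pm1}$. So $H^1(\Fcal_l)=0$ for $l\leq2$.

For $l\geq3$ we use induction, with $\Fcal_{-1}=0$. Over $\ZZ[1/2]$, the $2$-division polynomial gives an injection $\Fcal_{l-3}\to\Fcal_l$ whose cokernel is the pushforward of $\omega^{2l-8}$ from $Y_1(2)$. This stack is tame with affine coarse space, so the cokernel has no $H^1$.

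Over $\ZZ[1/3]$, the $3$-division polynomial gives $\Fcal_{l-4}\to\Fcal_l$, with cokernel the pushforward of $\omega^{2l-8}$ from $Y_0(3)=[Y_1(3)/\pm1]$. Now $Y_1(3)$ is tame with affine coarse space, and $-1$ acts trivially on the torsion-free group $H^0(Y_1(3),\omega^{2l-8})$. So this cokernel has no $H^1$ either.
\end{proof}

\subsection{The group $\NL$}
\mypar\label{par:NL} Let $\NL$ be the abelian group generated by a symbol $\omega$ and by symbols $H(m,\gamma)=H(m,-\gamma)$, where $\gamma\in\ZZ/2l$, $m>0$ and $m\equiv\gamma^2/4l \pmod 1$. The relations are
\begin{equation}\label{eq:rel}
\sum_{m>0,\ \gamma\in(\ZZ/2l)/\pm}c[m,\gamma]\,H(m,\gamma)=\frac{c[0,0]}{2}\,\omega ,
\end{equation}
one for each $\varphi\in J_{-8,l}(\ZZ)$, with coefficients $c[m,\gamma]$. The integer $c[0,0]$ is even. Indeed, it is congruent modulo $2$ to the constant term of $\varphi(\tau,0)E_{10}$, which vanishes because this form has weight $2$.

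\begin{prop}\label{prop:sturm}
Let $g\colon\NL\to\ZZ$ be a homomorphism and $p$ a prime. If $p$ divides $g(\omega)$ and $g(H(m,\gamma))$ for all $m\leq 11/12$, then $p$ divides $g$.
\end{prop}
\begin{proof}
Put $e_\gamma=2$ if $\gamma\in\{0,l\}$ and $e_\gamma=1$ otherwise, and set
\[ G_\gamma:=-\delta_{\gamma,0}\,g(\omega)+e_\gamma\sum_{m>0}g(H(m,\gamma))\,q^m. \]
By \eqref{eq:rel}, the vector $(G_\gamma)$ pairs to zero with every element of $J_{-8,l}(\CC)$. By Borcherds' duality theorem \cite[Thm.~3.1]{Bor99}, it is a holomorphic modular form of weight $21/2$, for the same representation as the theta series of $\langle 2l\rangle$.

The level of this representation may be divisible by $p$, so we change it. Let $B$ be the lattice with Gram matrix $\left(\begin{smallmatrix}2l&1\\1&2c\end{smallmatrix}\right)$, where $c$ is a positive multiple of $p$. Its determinant $\nu=4lc-1$ is prime to $p$. Put
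\[ \Phi_\mu:=\sum_{n\equiv\mu\ (\nu)}G_n\cdot q^{n^2/4l\nu},\qquad \mu\in\ZZ/\nu. \]
With the theta functions of $\langle2l\rangle$ in place of the $G_n$, this formula gives the theta functions of $B$. Hence $(\Phi_\mu)$ is a modular form of weight $11$ for the Weil representation of $B$. That representation has level $\nu$ and matrix entries integral away from $\nu$.

Thus each $\Phi_\mu$ is a modular form on $X(\nu)$ whose reduction at a prime above $p$ has $q$-order $>11/12$ at every cusp. The function $\Phi_\mu^{12}/\Delta^{11}$ then has zeros but no poles, so $\Phi_\mu\equiv0$. Letting $c\to\infty$ with $\mu$ fixed, we get $G_\mu\equiv0\pmod p$. This proves the claim for odd $p$.

For $p=2$ it remains to treat $H(m,0)$, and $H(m,l)$ with $m\geq1$. By the symmetries $r\mapsto -r$ and $r\mapsto 2l-r$, a form $\varphi$ of even weight and index $l$ satisfies, modulo $2$,
\[ \sum_m c[m,0]q^{-m}\equiv\varphi(\tau,0),\qquad \sum_m c[m,l]q^{-m}\equiv q^{l/4}\varphi(\tau,-\tau/2). \]
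For $\varphi_0=\theta_u$ with $u$ primitive, the first series starts with $1$ and the second has positive order. Write $l=4l'+i$ with $0\leq i\leq3$, and let $\varphi_1=\theta_{2u'}\cdot\phi_{0,1}^{\,i}$. Here $Q(u')=l'$, and $\phi_{0,1}=\zeta+10+\zeta^{-1}+\cdots\in J_{0,1}(\ZZ)$ is the weak Jacobi form of \cite[\S9]{EZ85}. For $\varphi_1$ the first series has no pole and the second starts with $q^{-i/4}$.

The relations attached to $\varphi_0E_4^{3n}/\Delta^{n+1}$ and $\varphi_1E_4^{3n}/\Delta^{n+1}$ now show, in this order and by induction on $n\geq0$, that $g$ is even on $H(n+1,0)$ and on $H(n+1+i/4,l)$.
\end{proof}

\section{Recap on K3 surfaces and Shimura varieties in mixed characteristic}\label{sec:recap}
In this section we collect what we need on the moduli of K3 surfaces, on the period map and on the cusps. The main outcome is that, away from codimension two, a double cover of $\Mcal_{2l}$ is an open substack of an integral model of a Shimura variety (Lemma \ref{lm:open}). From now on $l\geq2$.

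\subsection{Moduli of K3 surfaces}
\mypar\label{par:stacks} Let $\Mcal=\Mcal_{2l}$ be the stack over $\ZZ$ of K3 surfaces $X$ with at most rational double points, with a primitive ample class $L$ of degree $2l$. As in \cite{DL}, the class $L$ is a section of the relative Picard functor. The stack is algebraic of finite type, and it is separated by the Matsusaka--Mumford theorem. We write $\lambda_1$ for the class of the Hodge line bundle.

Let $\Kcal$ be the Deligne--Mumford stack of smooth K3 surfaces with a primitive nef class of degree $2l$. It is flat over $\ZZ$ of relative dimension $19$ \cite{Del81}. The contraction $\Kcal\to\Mcal$ is the functor of simultaneous resolutions of \cite{Art74a}. It is representable, and it is a universal homeomorphism.

For $d^2>4l(h-1)$, let $\Dcal_{d,h}\subset\Mcal_\QQ$ be the reduced divisor where the minimal resolution $\widetilde X$ carries a class $\beta$ with $\beta\cdot L=d$ and $\beta^2=2h-2$. It may be reducible. We use the same symbol for its closure in $\Mcal$ and for the fibres of this closure. The divisor $\Dcal_{0,0}$ parametrizes singular surfaces.

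Let $\Mcal^\flat\subset\Mcal$ be the open substack where $X$ is smooth or has a single node, and $c_1(L)\neq0$ in $H^1(\widetilde X,\Omega^1)$.

\begin{lm}\label{lm:codim}
The complement of $\Mcal^\flat$ has codimension $\geq2$ in every fibre of $\Mcal$. The stack $\Mcal$ is locally factorial, and so is $\Mcal_k$ for every field $k$.
\end{lm}
\begin{proof}
Let $\widetilde X$ have Picard number $\rho$, and consider the span of the Chern classes in $H^1(\widetilde X,\Omega^1)$. It has dimension $\rho$ in characteristic zero or finite height \cite[\S10]{GK00}. If $\widetilde X$ is supersingular, then $\rho=22$ \cite{MP15,KM16}, and the Picard group spans a submodule of colength $\leq 10$ in crystalline cohomology \cite{Art74b,Ogu79}. In that case the span has dimension $\geq11$.

The generic tangent space of an integral substack of a geometric fibre of $\Kcal$ is orthogonal to this span. So the supersingular locus has dimension $\leq9$, and the locus $\rho\geq3$ has codimension $\geq2$. Outside these loci we are in $\Mcal^\flat$.

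Deformations of $X$ are unobstructed. Indeed, $\Ext^2(\Omega_X,\Ocal_X)$ is dual to $H^0(\Omega_X)$, which embeds in $H^0(\Omega_{\widetilde X})=0$ because $\Omega_X$ is torsion-free. Deforming $L$ imposes one equation, and this equation is smooth when $c_1(L)\neq0$. Thus $\Mcal$ and its fibres are local complete intersections, smooth over the base outside the supersingular locus. They are locally factorial by \cite[XI, 3.14]{SGA2}.
\end{proof}

\mypar\label{par:cover} Fix a prime $p$. Until \parref{par:bases}, we set $k=\overline\FF_p$, $W=W(k)$ and $K=W[1/p]$, we fix an embedding $\overline K\subset\CC$, and we work over $W$.

Let $\Kt\to\Kcal$ be the \'etale double cover given by the orientations of the primitive cohomology \cite[\S5]{MP15}. Over the locus of smooth surfaces it is a double cover of $\Mcal^\flat$. Let $\pi\colon\Mt\to\Mcal^\flat$ be the normalization of $\Mcal^\flat$ in this cover, and $\iota$ its involution.

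Near a node, the universal surface has local equation $xy=z^2+bz+c$, where $b,c$ are functions on the base. The double cover
\begin{equation}\label{eq:cover} z^2+bz+c=0 \end{equation}
of the base is an \'etale chart of the functor of simultaneous resolutions, in every characteristic \cite{Art74a,SB21}. In particular it is smooth over $W$. The local monodromy is a reflection, so \eqref{eq:cover} is also a local equation of $\Mt$. Hence the restriction of $\Kt$ to $\Mcal^\flat$ is \'etale and surjective over $\Mt$, and $\Mt$ is a smooth separated Deligne--Mumford stack over $W$.

\subsection{The Shimura variety}
\mypar\label{par:shimura} Let $\Lambda=\II^2\oplus\Lambda_0$ be the primitive K3 lattice with the sign reversed, and $D$ a component of its period domain. Let $\Gamma\subset\SO(\Lambda)$ be the subgroup that preserves $D$ and acts trivially on $\Lambda^\vee/\Lambda=\ZZ/2l$. This group is perfect \cite[Thm.~1.7]{GHS09}. The stack $[\Gamma\backslash D]$ has a canonical model $\Sh$ over $\QQ$.

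Let $u,u'$ be a basis of a lattice with Gram matrix $\left(\begin{smallmatrix}2l&1\\1&2p\end{smallmatrix}\right)$. Then $\Lambda'=\II^2\oplus E_8^2\oplus\langle u,u'\rangle$ is self-dual at $p$, and $\Lambda$ is the orthogonal complement of $x=u-2lu'$. We use the following results of \cite{MP16}, \cite{KM16} and \cite[\S4]{AGHM18}. For (c), see \cite{MP15}, \cite{KM16} and \cite{IIK21}.
\begin{enumerate}[label=(\alph*)]
\item The Shimura variety of $\Lambda'$ has a smooth integral canonical model $\Scal'$. It carries a self-dual de Rham bundle with an isotropic line subbundle $\omega$. The Kodaira--Spencer map identifies the tangent bundle with $\Hom(\omega,\omega^\perp/\omega)$.
\item The special endomorphisms of the Kuga--Satake abelian scheme carry an integral quadratic form. Those of norm $Q(x)$ are parametrized by a stack $\Zcal$, finite and unramified over $\Scal'$, and $\Sh_K$ is a connected component of $\Zcal_K$. The locus over which a special endomorphism deforms is cut out by one equation. Across a square-zero thickening its de Rham class has a canonical lift, and the obstruction is the pairing of this lift with $\omega$.
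\item The period map extends to an \'etale morphism to $\Zcal$ from the locus $\Kt^{\rm sm}$ where $\Kt$ is smooth over $W$. It is compatible with $\ell$-adic cohomology for $\ell\neq p$.
\end{enumerate}
Let $\Scal$ be the normalization of $\Scal'$ in $\Sh_K$. We write $x$ also for its tautological special endomorphism. Let $\Ucal\subset\Scal$ be the open substack mapping to the smooth locus of $\Zcal/W$. It is open in $\Zcal$, and $\Ucal_K=\Sh_K$. Let $V\subset\Scal$ be the closed substack over which $x$ is divisible by $p$. It is supported in the special fibre, and it is empty unless $p^2\mid l$.

\begin{lm}\label{lm:V}
The substack $V$ is a Cartier divisor, and $\omega(V)|_V$ is trivial. The complement $\Sigma$ of $\Ucal$ in $\Scal\setminus V$ is finite. Both $\Scal\setminus V$ and its special fibre are locally factorial.
\end{lm}
\begin{proof}
Apply (b) to $x/p$. The ideal $I$ of $V$ is locally principal. The obstruction on the first infinitesimal neighbourhood of $V$ is a surjection $\omega|_V\to I/I^2$, hence an isomorphism.

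At a point of $\Zcal_k$ where $x$ is not divisible by $p$, its de Rham class is nonzero, by Dieudonn\'e theory. By (a) and (b), $\Zcal$ is smooth there unless this class spans $\omega$. As in \cite{Ogu79}, this cannot happen along a curve, for $\omega$ would be horizontal on it, contradicting (a). So this open part of $\Zcal$ is a local complete intersection, smooth outside finitely many points. In particular it is normal, and it contains $\Scal\setminus V$ as an open substack. We conclude by \cite[XI, 3.14]{SGA2}.
\end{proof}

\begin{lm}\label{lm:open}
The period map induces an open immersion $\Mt\subset\Ucal$. On the generic fibre, its complement has codimension $2$ and $\omega$ restricts to $\pi^*\lambda_1$.
\end{lm}
\begin{proof}
On the generic fibre this is the Torelli theorem, together with the surjectivity of the period map. By \parref{par:cover} and (c), there are \'etale maps to $\Ucal$ defined \'etale locally on $\Mt$. They agree on the generic fibre, and they glue because $\Mt$ is normal and $\Ucal$ is separated. Finally, a separated \'etale morphism of flat Deligne--Mumford stacks over $W$ is an open immersion if it is one on the generic fibre.
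\end{proof}

\subsection{Cusps and Borcherds products}
\mypar\label{par:frames} Let $\Xi=\ZZ\oplus\Lambda_0^\vee\oplus\ZZ$ be the dual of $\II\oplus\Lambda_0\subset\Lambda$. For $v=(n,r,j)\in\Xi$ we have $Q(v)=Q(r)-nj$, and we write $q^v=q^n\zeta^rs^j$. A modular form of weight $a$ for $\Gamma$ has a Fourier expansion supported in
\[ \Xi^+=\{v\in\Xi: Q(v)\leq0,\ n,j\geq0\}. \]
The coefficient of $s^j$ is a section of $\omega^a\otimes\Theta^j$ on $\Acal:=\Ecal\otimes\Lambda_0$, where $\Theta:=\Theta_{\Lambda_0}$. Each $y\in\Hom(\Xi,\ZZ)$ gives a derivation $\partial_y$, with $\partial_yq^v=y(v)q^v$.

Let $C$ be the interior of the cone dual to $\Xi^+$. We call \emph{frame} a basis $\sigma=(y_0,\dots,y_{18})$ of $\Hom(\Xi,\ZZ)$ with $y_0(n,r,j)=j$ and $y_1,\dots,y_{18}\in C$. We say that $w\in\Xi$ \emph{crosses} $\sigma$ if the numbers $y_i(w)$ take both signs. Only finitely many vectors of given norm cross $\sigma$.

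Every $w$ with $Q(w)>0$ and $y_0(w)>0$ crosses some frame. To see this, choose $y_1\in C$, primitive modulo $y_0$, with $y_1(w)<0$. Then complete to a basis and add large multiples of $y_1$ to the remaining vectors.

We shall use two kinds of regular local rings $R$, each with a distinguished element $t$:
\begin{itemize}
\item $R_\sigma=W[[t_0,\dots,t_{18}]]$, where the $t_i$ are the monomials dual to a frame $\sigma$, and $t=t_0\cdots t_{18}$;
\item $R_\xi=\widehat\Ocal_\xi[[s]]$, where $\widehat\Ocal_\xi$ is the complete local ring of $\Acal_W$ at a $k$-point $\xi$, over which we trivialize $\omega$ and $\Theta$, and $t=s$.
\end{itemize}

\mypar\label{par:cusps} Let $N$ be a power of a prime not dividing $2lp(4lp-1)$. Let $\Scal_N\to\Scal$ be the connected \'etale Galois cover of level $N$; it is a scheme. Put $A=\bigoplus_aH^0(\Scal,\omega^a)$. The toroidal and minimal compactifications of \cite[Thms.~1 and 3]{MP19}, which require no hypothesis on the level at $p$, give the following. Their description in terms of Fourier expansions is in \cite{HM20} and \cite[\S2]{Tay25}.
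\begin{enumerate}[label=(\roman*)]
\item $\Scal_N$ is open in a normal projective $W$-model of its Baily--Borel compactification. A power of $\omega$ extends to an ample line bundle on it, and the fibres of the boundary have dimension $\leq1$.
\item The expansions of the elements of $A$ have coefficients in $W$. There is a component of $\Scal_k$ on which a form vanishes exactly when its expansion vanishes modulo $p$. A rational function on this component whose expansion is killed by all the $\partial_y$ is a $p$-th power.
\item For $R=R_\sigma$ or $R_\xi$, the expansions define a morphism $\Spec R[1/t]\to\Scal$.
\end{enumerate}
To match these statements with the references, note that the boundary charts of \cite{MP19} are defined by normalization. Since $\Lambda$ splits two hyperbolic planes, the Levi factors at our two cusps have maximal level at $p$. So the charts are the smooth ones built from the torus with character group $\Xi$ and from $(\Acal,\Theta)$. In particular, the complete local ring at a zero-dimensional toroidal stratum is a power series ring over $W$ in $N$-th roots of monomials, which gives (ii). In (iii), the frame need not belong to the chosen fan. Indeed, each point of $\Spec R_\sigma[1/t]$ comes from a local homomorphism to a complete discrete valuation ring, and the resulting valuation on $\Xi$ lies in $C$, hence in some cone of the fan.

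\mypar\label{par:borcherds} We realize $H(m,\gamma)$ as the reduced divisor on $\Sh$ formed by the hyperplanes $w^\perp$, where $w\in\Lambda^\vee$ has $Q(w)=m$ and class $\pm\gamma$. It is defined over $\QQ$, and we extend it to $\Scal$ by taking its closure. For $\gamma=d$ and $m=d^2/4l-h+1$, it restricts on $\Mt_K$ to the reduced preimage of $\Dcal_{d,h}$ \cite{MaP13}.

For $\varphi\in J_{-8,l}(\ZZ)$, the Borcherds product $\Psi_\varphi$ is a meromorphic modular form for $\Gamma$ of weight $c[0,0]/2$, whose divisor is the left-hand side of \eqref{eq:rel} \cite[Thm.~13.3]{Bor98}. It has no character, because $\Gamma$ is perfect. Up to a monomial, its expansion is
\[ \prod_{v>0}(1-q^v)^{c[Q(v),v]}, \]
where $\Xi$ is ordered first by $j$, then by $n$, then by $r$. The product of the factors with $j>0$ is a power series in $s$ with constant term $1$, whose coefficients are Jacobi forms over $\ZZ$ (see \cite{GN98}, \cite{HM20}).

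\begin{lm}\label{lm:injective}
The resulting map $\NL\to\Pic(\Sh_\CC)$ is injective.
\end{lm}
\begin{proof}
An element of the kernel gives a meromorphic modular form whose divisor is a combination of the $H(m,\gamma)$. By Bruinier's converse theorem \cite[Thm.~5.12]{Bru02a}, this form is a multiple of the Borcherds product of some $\varphi\in J_{-8,l}(\CC)$ with integral polar coefficients. By Lemma \ref{lm:vanishing} applied to $\vartheta\varphi$, the polar part map on $J_{-8,l}(\ZZ)$ is injective after tensoring with any field. Hence $\varphi\in J_{-8,l}(\ZZ)$.
\end{proof}

\section{Integral Picard group of $\Mcal_{2l}$}\label{sec:Pic}
We first compute the Picard groups of the fibres of $\Ucal$, treating separately the primes different from $p$ and the prime $p$. We then show that $\Mt_k$ contains all codimension one points of $\Ucal_k$ (Proposition \ref{prop:image}), and we descend along $\pi$.

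\subsection{Comparison of \'etale cohomology}
\mypar Let $\Ucal_N$ be the preimage of $\Ucal$ in $\Scal_N$. For a line bundle on $\Sh_\CC$, let $\deg$ be its degree with respect to $\omega$, as a Weil divisor class on the Baily--Borel compactification.

\begin{prop}\label{prop:lefschetz}
\begin{enumerate}
\item The scheme $\Ucal_{N,k}$ is connected. In particular $\Ucal_k$ and $\Mcal_k$ are integral.
\item For $i\leq2$ and $n$ prime to $p$, there are isomorphisms $H^i(\Ucal_\CC,\mu_n)\simeq H^i(\Ucal_k,\mu_n)$, compatible with the Chern classes of line bundles on $\Ucal$.
\item If $\Lcal\in\Pic(\Ucal)$ restricts on $\Ucal_k$ to the class of a nonzero effective divisor, then $\deg\Lcal_\CC>0$. In particular $H^0(\Ucal_k,\Ocal)=k$.
\end{enumerate}
\end{prop}

The irreducibility of the moduli space is already known, by \cite{MP15} and \cite{Mad25}.

\begin{proof}
We use Deligne's Lefschetz theorem (see \cite{Kat93}): for a smooth locally closed subvariety of projective space, of pure dimension $e$, restriction to a general hyperplane section is bijective on $H^i(-,\mu_n)$ for $i<e-1$. Hyperplanes over $W$ can be chosen general in both fibres at once.

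Cut the compactification \parref{par:cusps}(i) by two general hyperplanes. The result $P$ is projective and flat over $W$, and it misses both the boundary and $\Sigma$. We now contract $V$, following an argument of Keel \cite{Kee99}.

By Lemma \ref{lm:V}, the line bundle $\Ncal=\omega(V)$ on $P$ is nef. By Fujita vanishing over a noetherian base \cite[Thm.~1.5]{Kel03}, there is $j>0$ such that
\[ H^1(P,\Ncal^e(-jV))=H^1(P,\omega^j\otimes\Ncal^{e-j})=0\qquad\text{for all } e\geq j. \]
The kernel of $\Pic(jV)\to\Pic(V)$ is killed by a power of $p$. So for $e$ sufficiently divisible, $\Ncal^e$ is trivial on $jV$, and a trivialization lifts to a section on $P$. A general section of $\Ncal^e$ therefore has no zero on $V$. Moreover the sections of $\Ncal^e$ embed $P\setminus V$, since they include those of $\omega^e$.

Thus a general section cuts out a subscheme $Y\subset\Ucal_N$, smooth and projective over $W$ of relative dimension $16$. Both fibres of $Y$ are obtained by three general hyperplane sections. For $i\leq15$, smooth proper base change gives
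\[ H^i(\Ucal_{N,\overline K},\mu_n)\simeq H^i(Y_{\overline K},\mu_n)\simeq H^i(Y_k,\mu_n)\simeq H^i(\Ucal_{N,k},\mu_n). \]
The case $i=0$, with Lemmas \ref{lm:codim} and \ref{lm:open}, gives (1). The composite is the specialization map of the smooth $W$-scheme $\Ucal_N$, so it is equivariant for the group of $\Ucal_N\to\Ucal$. The Hochschild--Serre spectral sequence gives (2).

For (3), cut $Y$ further down to a smooth projective curve over $W$. If all the hyperplanes are general, its special fibre meets the given divisor in a nonempty finite set. So $\Lcal$ has positive degree on both fibres of the curve. The generic fibre is a complete intersection of multiples of $\omega$, hence $\deg\Lcal_\CC>0$.
\end{proof}

\begin{lm}\label{lm:generic}
The generic stabilizers of $\Mcal_k$ and $\Ucal_k$ are trivial. The same holds over $\CC$.
\end{lm}
\begin{proof}
By Lemma \ref{lm:open} it suffices to treat $\Mcal$. By Proposition \ref{prop:lefschetz}(1), applied to all powers $N$ of a suitable prime $\ell$, the monodromy on primitive $\ell$-adic cohomology is open in the orthogonal group. So an automorphism of the generic surface acts on this cohomology by $\pm1$. If it acts by $1$, it is trivial, because $\Ucal_N$ is a scheme.

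Suppose that it acts by $-1$. As $\Mcal$ is separated, it specializes to every smooth polarized surface. Take a smooth Weierstrass K3 surface with section $O$ and fibre $f$, and $L=O+(l+1)f$. The automorphism would send $f$ to $L/l-f$, which is not an integral class.
\end{proof}

\subsection{Logarithmic derivatives}
We first write down the divisors $H(m,\gamma)$ near the cusps.

\begin{lm}\label{lm:local}
The morphisms $\Spec R[1/t]\to\Scal$ miss $V$, and their special fibres dominate $\Ucal_k$. If $R=R_\xi$, the pullback of $H(m,\gamma)$ is the divisor of an element of $\widehat\Ocal_\xi$. If $R=R_\sigma$, it is the divisor of $\prod(1-q^w)$. Here $w$ runs, up to sign, over the vectors crossing $\sigma$ with $Q(w)=m$ and class $\pm\gamma$.
\end{lm}
\begin{proof}
All the special fibres dominate the component described in \parref{par:cusps}(ii). On $H(1/4l,1)$, the vector $u'$ of \parref{par:shimura} is a special endomorphism, and $(x,u')=1-4lp$ is prime to $p$. Special endomorphisms specialize, so the closure of $H(1/4l,1)$ misses $V$.

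Choose a frame crossed by $w=(0,u/2l,1)$. The flat divisor $q^w=1$ of $\Spec R_\sigma[1/t]$ maps into $H(1/4l,1)$ and has nonempty special fibre. Hence the component is not contained in $V$, so it is the closure of $\Ucal_k$. For every $R$, the pullback of $V$ is a Cartier divisor whose support is strictly contained in the irreducible special fibre. It is therefore empty.

By Lemma \ref{lm:V}, the pullback of $H(m,\gamma)$ is now a Cartier divisor with no vertical component. Take $\varphi=\theta_vE_4^{3n}/\Delta^{n+1}$, with $v\in E_8$ primitive, $Q(v)=l$ and $n$ large. All its coefficients are nonnegative and $c[m,\gamma]>0$. So $\Psi_\varphi$ is holomorphic and vanishes on $H(m,\gamma)$. It lies in $A[1/p]$, since its coefficients are integers. Thus the components of the pullback are among those of $\dv\Psi_\varphi$.

In $R_\xi[1/s]$, the form $\Psi_\varphi$ is a unit times an element of $\widehat\Ocal_\xi$, and prime elements of $\widehat\Ocal_\xi$ remain prime in $R_\xi$. This proves the claim for $R_\xi$.

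In $R_\sigma[1/t]$, the form $\Psi_\varphi$ is a unit times a finite product of factors $1-q^w$ with $w$ crossing $\sigma$. Each prime factor of these passes through the origin $t_0=\dots=t_{18}=0$ of the generic fibre. So the multiplicities can be computed in $\CC[[t_0,\dots,t_{18}]]$, that is, analytically. There, the hyperplanes of $D$ that reach the cusp give exactly the divisors $q^w=1$.
\end{proof}

\begin{prop}\label{prop:key}
Let $Z=\sum b(m,\gamma)H(m,\gamma)$ be a finite integral combination. Let $F$ be a nonzero rational section of $\omega^a$ on $\Ucal_k$ such that $\dv F\equiv Z_k$ modulo $p$.
\begin{enumerate}
\item There is $\varphi\in J_{-8,l}(\ZZ)$ with $c[m,\gamma]\equiv b(m,\gamma)\pmod p$ for all $m>0$.
\item If $Z=0$, then $p$ divides $a$, and $F$ is the $p$-th power of a rational section of $\omega^{a/p}$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $F$ as a quotient of reductions of elements of $A$. This gives an expansion in the fraction field of $k[[\Xi^+]]$, which we also write as $F=F_0s^{j_0}+F_1s^{j_0+1}+\cdots$ with $F_0\neq0$. Let $\partial=\partial_{y_0}=s\,\partial/\partial s$. Then
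\begin{equation}\label{eq:dlog}
\frac{\partial F}{F}=j_0+\sum_{j\geq1}\psi_js^j,
\end{equation}
where $\psi_j$ is a rational section of $\Theta^j$ on $\Acal_k$.

\emph{Step 1: the $\psi_j$ are Jacobi forms.} The ring $R_\xi/p$ is factorial. By Lemma \ref{lm:local}, in its fraction field we can write
\begin{equation}\label{eq:factor}
F=\epsilon\, s^i\, g\, f^p,
\end{equation}
where $\epsilon$ is a unit and $g$ does not depend on $s$. Hence $\partial F/F=i+\partial\epsilon/\epsilon$ lies in $R_\xi/p$. So each $\psi_j$ is regular at every point $\xi$.

\emph{Step 2: their polar coefficients.} In the same way, in the fraction field of $R_\sigma/p$,
\[ F=\epsilon\, t_0^{i_0}\cdots t_{18}^{i_{18}}\, f^p\prod_w(1-q^w)^{b(w)}. \]
Here $w$ runs up to sign over the vectors crossing $\sigma$, chosen with $y_0(w)\geq0$, and $b(w)$ stands for $b(Q(w),w)$. Therefore
\[ \frac{\partial F}{F}=i_0+\frac{\partial\epsilon}{\epsilon}-\sum_w b(w)\,y_0(w)\,\frac{q^w}{1-q^w}. \]
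Expand in powers of $t_0$ and compare with \eqref{eq:dlog}. Let $v=(n,r,j)$ with $j\geq1$ and $Q(v)>0$. By \parref{par:frames} we may assume that $v$ crosses $\sigma$. Then $q^v$ does not occur in the power series $\partial\epsilon/\epsilon$. So if $j=1$, the coefficient of $q^v$ in \eqref{eq:dlog} is $-b(v)$. If $Z=0$, this coefficient vanishes for every $j$.

By Lemma \ref{lm:lifting}, we have $-\psi_1=\vartheta\varphi'$ with $\varphi'\in J_{-8,l}(\ZZ)\otimes k$. The polar coefficients of $\varphi'$ are the classes of the $b(m,\gamma)$. Applying an $\FF_p$-linear retraction $k\to\FF_p$ and lifting to $\ZZ$ proves (1).

\emph{Step 3: the case $Z=0$.} By Lemma \ref{lm:vanishing} all the $\psi_j$ vanish, so $\partial F=j_0F$. The expansion of $F$ is invariant under the elements of $\Gamma$ that act on $\Xi$. These include the exchange of $n$ and $j$ composed with a reflection of $E_8$, and the maps
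\[ (n,r,j)\longmapsto\bigl(n+(r,\kappa)+jQ(\kappa),\ r+j\kappa,\ j\bigr),\qquad\kappa\in\Lambda_0. \]
Hence $\partial_yF=j_0F$ for each of the linear forms $y=j$, $y=n$ and $y=n+(r,\kappa)+jQ(\kappa)$. Subtracting, we find $\partial_yF=-j_0Q(\kappa)F$ for $y=(r,\kappa)$. The left side is additive in $\kappa$, whereas $Q$ is not additive modulo $p$. So $p$ divides $j_0$, and all the $\partial_y$ kill $F$.

Let $\mathrm{Ha}$ be the Hasse invariant of elliptic curves. It has weight $p-1$, expansion $1$ and simple zeros. Then $F_0\mathrm{Ha}^a$ is a rational section of the $p$-th power of $\omega^a\otimes\Theta^{j_0/p}$ on $\Acal_k$. All derivatives of its expansion vanish, so it is a $p$-th power. On the other hand, \eqref{eq:factor} with $g=1$ shows that $\dv F_0$ is divisible by $p$. Thus $a\cdot\dv\mathrm{Ha}$ is divisible by $p$, and $p\mid a$.

Finally, divide $F$ by the $p$-th power of any nonzero rational section of $\omega^{a/p}$, and apply \parref{par:cusps}(ii).
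\end{proof}

\subsection{The Picard group of the Shimura variety}
\mypar\label{par:fg} We recall a standard fact. Let $\mathcal X$ be a smooth integral separated stack of finite type over an algebraically closed field, with finite inertia and trivial generic stabilizer. Suppose that $\Pic(\mathcal X)$ has no $\ell$-torsion, for some invertible prime $\ell$. Then $\Pic(\mathcal X)$ is finitely generated, and it does not change under algebraically closed field extensions.

Indeed, take a normal compactification of the coarse space. Its class group maps to $\Pic(\mathcal X)$ with finitely generated kernel and cokernel, and it is an extension of a finitely generated group by the points of the Picard variety. This abelian variety has finite $\ell$-power torsion, so it is zero.

\begin{thm}\label{thm:PicU}
The group $\NL$ is free of finite rank, and
\[ \NL\simeq\Pic(\Ucal)\simeq\Pic(\Ucal_\CC)\simeq\Pic(\Ucal_k). \]
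\end{thm}
\begin{proof}
The stack $\Ucal$ is smooth with integral special fibre, so $\Pic(\Ucal)=\Pic(\Ucal_K)$. This group injects into $\Pic(\Ucal_\CC)$, because regular functions are constant. The generators of $\NL$ are defined on $\Ucal$, so by Lemma \ref{lm:injective} we have
\[ \NL\subset\Pic(\Ucal)\subset\Pic(\Ucal_\CC). \]
As $\Gamma$ is perfect, $H^1(\Ucal_\CC,\mu_n)=0$ for all $n$. By \parref{par:fg}, the group $\Pic(\Ucal_\CC)$ is free of finite rank. By \cite{BLMM17}, the image of $\NL$ spans $H^2(\Ucal_\CC,\QQ)$. So $\NL$ has finite index in $\Pic(\Ucal_\CC)$, and the Kummer sequence gives $\Pic(\Ucal_\CC)\otimes\ZZ_\ell=H^2(\Ucal_\CC,\ZZ_\ell(1))$ for every $\ell$.

It also follows that the Galois group of $K$ acts trivially on $\Pic(\Ucal_{\overline K})=\Pic(\Ucal_\CC)$. By Hensel's lemma $\Ucal$ has a $K$-point, so $\Pic(\Ucal)=\Pic(\Ucal_\CC)$.

We claim that $\NL/p\to\Pic(\Ucal_k)/p$ is injective. Suppose that $a\omega-Z$ is divisible by $p$ on $\Ucal_k$. By Lemma \ref{lm:generic}, line bundles on $\Ucal_k$ have rational sections, so there is an $F$ as in Proposition \ref{prop:key}. By part (1), modulo a relation \eqref{eq:rel} and modulo $p\NL$ we may assume $Z=0$. Part (2) then gives $p\mid a$, which proves the claim. Part (2) with $a=0$ also shows that $\Pic(\Ucal_k)$ has no $p$-torsion.

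By the claim, $\NL/p\to\Pic(\Sh_\CC)/p$ is injective, so the index of $\NL$ is prime to $p$. The prime $p$ was arbitrary, hence $\NL=\Pic(\Sh_\CC)$.

Let now $\ell\neq p$. By Proposition \ref{prop:lefschetz}(2), the group $\Pic(\Ucal_k)$ has no $\ell$-torsion, so it is free of finite rank by \parref{par:fg}. The composite
\[ \NL\otimes\ZZ_\ell\to\Pic(\Ucal_k)\otimes\ZZ_\ell\hookrightarrow H^2(\Ucal_k,\ZZ_\ell(1))\simeq H^2(\Ucal_\CC,\ZZ_\ell(1)) \]
is bijective. So $\NL\to\Pic(\Ucal_k)$ is injective, and its cokernel is a finite $p$-group. The cokernel is zero by the claim.
\end{proof}

\subsection{The image of the period map}
The next lemma is due to Matsumoto \cite{Mat15} when $p\geq5$. We need it for all $p$.

\begin{lm}\label{lm:good}
Let $X$ be a K3 surface of Picard number $20$ over $\overline K$, with a nef and big class $L$. Over a finite extension of $W$, the surface has a smooth proper model, in the category of algebraic spaces, on whose special fibre $L$ is nef.
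\end{lm}
\begin{proof}
By the theorem of Shioda and Inose (see \cite{SI77}, \cite{Shi06}), $X$ is birational to
\[ y^2=x^3-\frac{c_4}{48}x-\frac{c_6}{864}+t+t^{-1},\qquad c_4^3=j_1j_2,\quad c_6^2=(j_1-1728)(j_2-1728), \]
where $j_1,j_2$ are invariants of elliptic curves with complex multiplication. The numbers $c_4$, $c_6$ and $(c_4^3-c_6^2)/1728=j_1+j_2-1728$ are algebraic integers.

After a finite extension there is therefore an integral Weierstrass equation with invariants exactly $c_4$ and $c_6$. If the discriminant is nonzero, rescale a semistable model. If it is zero, take $y^2+a_1xy=x^3$. We obtain the integral model
\[ y^2+a_1txy+a_3t^3y=x^3+a_2t^2x^2+a_4t^4x+t^5+a_6t^6+t^7. \]

We claim that its special fibre has only rational double points. The singular points lie over $t=0,\infty,\pm1$, with at most one in each fibre. Over $0$ and $\infty$, the weighted initial form is $y^2=x^3+t^5$, so the point has type $E_8$. Over $t=\pm1$, put $v=t\mp1$. The local equation is
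\[ y^2+axy-bx^2-x^3=v^2/(v\pm1). \]
Unless $p=2$ and $a=0$, the tangent cone is reduced and the point has type $A_n$. In the remaining case, a linear change of $y$ gives $y^2=x^3+v^3+O(v^4)$, which has type $D_4$.

By \cite{Art74a} we get a smooth model after a further extension. By \cite[Prop.~4.5]{LM18}, flops make any given ample class of $X$ nef on the special fibre. Flops change the specialization map by reflections in $(-2)$-classes, and the Weyl chambers are locally finite in the positive cone. So if the ample ray is close enough to the ray of $L$, then $L$ becomes nef too.
\end{proof}

\begin{prop}\label{prop:image}
The complement of $\Mt_k$ in $\Ucal_k$ has codimension $\geq2$.
\end{prop}
\begin{proof}
Suppose that the complement contains a prime divisor $T$. By Lemma \ref{lm:codim} and the \'etaleness of the period map, $T$ misses the image of $\Kt^{\rm sm}$. By Theorem \ref{thm:PicU}, $\Ocal(T)$ lifts to some $\Lcal\in\Pic(\Ucal)$. By Proposition \ref{prop:lefschetz}(3), $\deg\Lcal_\CC>0$.

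Choose a maximal order in an indefinite quaternion division algebra over $\QQ$ that is split at $p$. Its trace zero part $\Lambda_1$ is an even lattice of signature $(1,2)$. Embed it in $\II^2\oplus E_8^2\subset\Lambda$ \cite[Thm.~1.12.4]{Nik80}. Let $G\subset\SO(\Lambda\otimes\ZZ_{(p)})$ be the subgroup preserving $D$.

For $g\in G$, the lattice $g\Lambda_1$ defines a quaternionic Shimura curve mapping to $\Sh_K$, with maximal level at $p$ and sufficiently small level elsewhere. This curve has a smooth proper model $C_g$ over $W$. The map extends to $C_g\to\Scal'$ by the extension property of canonical models, and hence to $C_g\to\Scal$ by normality.

By Deuring's lifting argument and Serre--Tate theory, every $k$-point of $C_g$ lifts to a point with complex multiplication. Such a point is the period of a quasi-polarized K3 surface $(X,L)$ of Picard number $20$. In $H^2(X,\ZZ_{(p)})$, the orthogonal complement of $g(\II^2\oplus E_8^2)$ is unimodular and algebraic, and $L$ is primitive in it. So there is $\beta\in\Pic(X)$ with $\beta\cdot L$ prime to $p$.

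On the special fibre of the model given by Lemma \ref{lm:good}, the class $L$ is therefore primitive, and $c_1(L)\neq0$ in $H^1(\Omega^1)$. Since $\Scal$ is separated, our $k$-point lies in the image of $\Kt^{\rm sm}$. Hence $C_g$ maps to $\Ucal\setminus T$, and $\Lcal$ has degree $0$ on both fibres of $C_g$.

We now work over $\CC$. For $g\in G$, let $T_g$ be the Hecke operator on $\Pic(\Sh_\CC)\otimes\RR=H^2(\Sh_\CC,\RR)$, normalized so that it fixes $\omega$. By the projection formula, $T_g$ preserves $\deg$, and $T_g\Lcal$ has degree $0$ on $C_1$.

The space $H^2$ is that of square integrable harmonic $2$-forms (see \cite{BLMM17}). On it, $T_g$ is an average of translations, with adjoint $T_{g^{-1}}$. By strict convexity of the norm, a form fixed by all the $T_g$ is invariant under $G$. As $G$ is dense in the connected real group, such a form is a multiple of the K\"ahler form.

So the orthogonal projection onto $\RR\omega$ is a finite sum $\sum a_gT_g$, and $\sum a_g=1$. It sends $\Lcal$ to $c\,\omega$ with $c=\deg\Lcal/\deg\omega>0$. But $c\,\omega$ has degree $0$ on the complete curve $C_1$, which is absurd.
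\end{proof}

\subsection{Computation of $\Pic(\Mcal_{2l})$}
\mypar\label{par:pullback} Let $\Omega$ be $k$ or $\CC$. By Lemmas \ref{lm:codim} and \ref{lm:open}, Theorem \ref{thm:PicU} and Proposition \ref{prop:image}, we have a homomorphism
\[ \pi^*\colon\Pic(\Mcal_\Omega)=\Pic(\Mcal^\flat_\Omega)\longrightarrow\Pic(\Mt_\Omega)=\NL, \]
and regular functions on these stacks are constant.

The ramification divisor of $\pi$ is $H(1,0)$. Write it as $\mathsf R_0+\mathsf R_1$, where $\mathsf R_1=H(1/4,l)$ if $l\equiv1\pmod4$, and $\mathsf R_1=0$ otherwise. A nonzero $\mathsf R_i$ has nonzero class, so it meets $\Mt_\Omega$.

For $d\in I_l$ put $H_d:=H(m,d)$, where $m$ is the fractional part of $d^2/4l$. These are exactly the $H(m,\gamma)$ with $m<1$. The only one that contains a component of the ramification divisor over $\CC$ is $H_l=\mathsf R_1$, for $l\equiv 1\pmod 4$. Hence on the generic fibre, and so over $W$,
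\[ \pi^*\lambda_1=\omega,\qquad\pi^*\Dcal_d=\varepsilon_dH_d. \]

\begin{lm}\label{lm:descent}
The map $\pi^*$ is injective. If $l\equiv1\pmod4$, its image does not contain $H_l$.
\end{lm}
\begin{proof}
Suppose that $\pi^*E-e\,\mathsf R_1=\dv F$, where $E$ is a divisor on $\Mcal^\flat_\Omega$ and $e\in\{0,1\}$. Then $\iota F=\pm F$.

In characteristic $\neq2$, the smoothness of \eqref{eq:cover} shows that the fibre of $\mathsf R_0+\mathsf R_1$ is reduced. Along each of its components, pullbacks have even order and anti-invariant functions have odd order. Looking at $\mathsf R_0$, we see that $F$ is invariant. In characteristic $2$ this is automatic. By Lemma \ref{lm:generic}, $F$ is a rational function on $\Mcal_\Omega$. Taking $e=0$ proves injectivity.

If $e=1$ and $l\equiv1\pmod4$, then $\mathsf R_{1,\Omega}$ is the pullback of an effective divisor. Take a point of $\mathsf R_{1,\Omega}$. The surface $\widetilde X$ has an exceptional curve $\delta$ and a class $\beta$ with $L-2\beta=\delta$, and $\beta$ deforms along $\mathsf R_1$.

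Regard $c_1(\delta)\in H^1(\Omega^1_{\widetilde X})\simeq H^1(T_{\widetilde X})$ as a first-order deformation. It is tangent to $\Mt_\Omega$, since $\delta\cdot L=0$. It is trivial away from $\delta$, so it induces the trivial deformation of the normal surface $X$. Thus it is killed by $d\pi$, and it is tangent to every pullback divisor through the point. But $\delta\cdot\beta=1$, so it is not tangent to $\mathsf R_{1,\Omega}$. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
The first theorem of the Introduction holds over $\Omega=\overline\FF_p$ and over $\Omega=\CC$.
\end{thm}
\begin{proof}
By Lemma \ref{lm:descent}, $\Pic(\Mcal_\Omega)$ is a subgroup of $\NL$, so it is free. Since $\NL$ is free of finite rank, Proposition \ref{prop:sturm}, applied to all primes, shows that $\NL$ is generated by $\omega$ and the $H_d$ with $m\leq11/12$.

Let $\mathsf N\subset\NL$ be generated by $\omega$ and the $\varepsilon_dH_d$ for these $d$. It lies in the image of $\pi^*$. If $l\not\equiv1\pmod4$, then $\mathsf N=\NL$. Otherwise $\mathsf N$ has index $\leq2$, and the image of $\pi^*$ is a proper subgroup. In both cases the image equals $\mathsf N$. This proves the statements on generators.

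By the definition of $\NL$, the relations among $\omega$ and the $H_d$ come from the forms $\varphi\in J_{-8,l}(\ZZ)$ with $c[m,\gamma]=0$ for $m\geq1$. By Lemma \ref{lm:vanishing}, the relation determines $\varphi$. The condition on $\varphi$ says precisely that $\Delta\varphi\in J^{\rm cusp}_{4,l}(\ZZ)$. In terms of the coefficients $c(n,r)$ of $\Delta\varphi$, the relation reads
\[ \sum_{d\in I_l}c(h(d),d)\,H_d=\frac{c(1,0)}{2}\,\omega. \]
If $\varepsilon_l=2$, the coefficient of $H_l$ is even, because $H_l\notin\mathsf N$. Substituting $H_d=\pi^*\Dcal_d/\varepsilon_d$ gives the exact sequence.
\end{proof}

\mypar\label{par:bases} We can now finish the proof of the first theorem. Since $\Pic(\Mcal_{\overline\QQ})$ injects into $\Pic(\Mcal_\CC)$, we may apply \parref{par:fg} to $\Mcal^\flat$ over $\overline\QQ$ and over $\overline\FF_p$. So Theorem \ref{thm:main} holds over every algebraically closed field.

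For an arbitrary field $k$, the map $\Pic(\Mcal_k)\to\Pic(\Mcal_{\overline k})$ is injective because regular functions are constant. It is surjective because the generators are defined over the prime field. Finally, $\Mcal$ is locally factorial with integral fibres over $\ZZ$, so $\Pic(\Mcal)=\Pic(\Mcal_\QQ)$.\qed

\section{Some explicit computations}\label{sec:computations}
In this last section we extract bases in low degree, and we write the class of $\Dcal_{0,0}$ in terms of our generators. The base is any field or $\ZZ$.

\subsection{Bases for $l\leq16$}
\mypar By \cite[\S\S9--10]{EZ85} and \cite{SZ88}, the rank of $J^{\rm cusp}_{4,l}(\ZZ)$ is
\[ \sum_{\nu=0}^l\left(\dim S_{4+2\nu}(\mathrm{SL}_2(\ZZ))-\left\lfloor\frac{\nu^2}{4l}\right\rfloor\right). \]
It equals $0$ for $l=2,\dots,6,8,9,12$. It equals $1$ for $l=7,10,11,14,15,16$, and $2$ for $l=13$.

\begin{proof}[Proof of the second theorem of the Introduction]
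If the rank is $0$ there is nothing to prove. For $l=13$, the fractional parts attached to $d=7$ and $d=10$ are $49/52$ and $48/52$. Both exceed $11/12$. So the other classes generate, and their number is the rank of the Picard group.

In the remaining cases it suffices to find a relation in which the omitted $\Dcal_d$ has coefficient $1$. If $u,u'\in E_8$ are primitive with $Q(u)=Q(u')=l$, then $\theta_u-\theta_{u'}$ is a cusp form. Since $h(d)=1$, the coefficient of $\Dcal_d$ is the number of roots $\alpha$ with $(\alpha,u)=d$, minus the same number for $u'$.

Use the coordinates in which the roots are $\pm e_i\pm e_j$ and $\frac12(\pm1,\dots,\pm1)$ with an even number of minus signs. Take the following vectors, where exponents denote repetitions:
\[\begin{array}{c|c|c|c}
l&d&u&u'\\ \hline
7&5&(3,2,1,0^5)&(3,1^5,0^2)\\
10&6&(4,2,0^6)&(4,1^4,0^3)\\
11&6&(4,2,1^2,0^4)&(4,1^6,0)\\
14&7&(4,3,1^3,0^3)&(5,1^3,0^4)\\
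15&7&(5,2,1,0^5)&(5,1^5,0^2)\\
16&7&(5,2,1^3,0^3)&(5,1^6,-1)
\end{array}\]
In each row, $e_1+e_2$ is the only root with $(\alpha,u)=d$, and no root has $(\alpha,u')=d$.
\end{proof}

\subsection{The divisor of singular surfaces}
\mypar Let $u\in E_8$ be primitive with $Q(u)=l$. Let $n_u(h,d)$ be the number of vectors $\alpha\in E_8$ with $Q(\alpha)=h$ and $(\alpha,u)=d$. Over $\CC$ and with rational coefficients, the following relation is the one given by the quasi-pullback of Borcherds' form of weight $12$ \cite{BKPS98}.

\begin{prop}
In $\Pic(\Mcal_{2l})$ we have
\[ [\Dcal_{0,0}]=\bigl(24+n_u(1,0)\bigr)\,\lambda_1-\sum_{d\in I_l}\frac{2\,n_u(h(d),d)}{\varepsilon_d}\,[\Dcal_d]. \]
\end{prop}
\begin{proof}
The relation \eqref{eq:rel} for $\theta_u/\Delta$ is
\[ H(1,0)+\sum_{d\in I_l}n_u(h(d),d)\,H_d=\frac{24+n_u(1,0)}{2}\,\omega. \]
Now use $\pi^*\Dcal_{0,0}=2H(1,0)$ and the injectivity of $\pi^*$.
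\end{proof}

\mypar For $l=2,3,4$, the roots orthogonal to $u$ form systems of type $D_7$, $E_6+A_1$ and $A_7$. The coefficient of $\lambda_1$ is then $108$, $98$ and $80$, as in \cite{DL}.

For $l=3$, the coefficient of $[\Dcal_{3,1}]$ is $-4$, rather than the value $78$ stated there. This agrees with the computation of the discriminant in that paper. If $h_2$ and $h_3$ are the tautological classes of the quadric and of the cubic, the discriminant has class $78h_2+98h_3$, while $\lambda_1=h_2+h_3$ and $[\Dcal_{3,1}]=5h_2$.

\end{document}
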